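\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\ord}{ord}
\tikzset{bullet/.style={circle, fill=black, inner sep=1.5pt}}

\begin{document}

\title{Atomic singular fibers and Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the Morsification conjecture of Xiao and Reid, which predicts that a singular fiber in a holomorphic family of curves can be split into Lefschetz fibers and multiples of smooth curves. Counterexamples exist in every genus $g\geq 4$. In every genus $g\geq 394$ we give a fiber with three smooth components that does not split for any choice of complex structure, so Takamura's conjecture on absolutely atomic fibers fails as well. The obstruction comes from substitutions at a bad vertex of the dual graph.
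\end{abstract}

\maketitle

\section{Introduction}

A \emph{degeneration} of genus $g$ is a proper holomorphic map $f\colon M\to\Delta$ from a smooth complex surface onto a disk, whose fibers other than $F=f^{-1}(0)$ are smooth connected curves of genus $g$. We assume that $F$ contains no $(-1)$-sphere. A \emph{deformation} of $f$ is a proper holomorphic map $(f,s)\colon\cM\to\Delta\times\Delta'$ from a smooth threefold, where $s$ is a submersion, which restricts to the given map on $M=s^{-1}(0)$. Both disks may be shrunk at will. The deformation \emph{splits} $F$ if $f$ has at least two singular fibers on the surfaces $s=\mathrm{const}\neq0$, and a degeneration with no such deformation is called \emph{atomic}. The basic atomic fibers are the reduced curves with exactly one node and the multiples of smooth curves. We call these \emph{Morse fibers}.

The Morsification conjecture of Xiao and Reid~\cite{Reid} asserts that every degeneration can be deformed to a fibration whose singular fibers are all Morse (see~\cite{AK} for a survey). Such splittings were constructed by Moishezon~\cite{Mo} in genus one and by Horikawa~\cite{Ho} in genus two, and Arakawa and Ashikaga~\cite{AA} studied the hyperelliptic case. Takamura~\cite{Ta1,Ta2} considered a weaker form, in which the complex structure may be changed before each splitting. He called a degeneration \emph{absolutely atomic} if all topologically equivalent degenerations are atomic. He conjectured that only Morse fibers are absolutely atomic, and proved this for $g\leq5$. More recently, Morsification has served as a hypothesis for slope equalities of fibered surfaces~\cite{En}. We know of no earlier counterexample to either form.

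Our goal is to show that both forms are false. A splitting factors the monodromy of $f$, so the question is one about monodromy substitutions on a plumbing. A vertex of a plumbing graph is \emph{bad} if the absolute value of its self-intersection is smaller than its valence. Gay and Mark~\cite{GM} constructed Lefschetz fibrations on plumbings without bad vertices. Choi~\cite{Ch} handled the bad central vertex of certain $3$-legged resolution graphs: he added a genus to the fiber, inserted canceling pairs into the monodromy, and performed substitutions to reach rational homology ball fillings. We consider singular fibers with one bad vertex, and obtain an obstruction to splitting. The fibers are the following normal crossing curves with smooth components (see Figure~\ref{graphs}). In both families $D_1$ and $D_2$ are disjoint.
\begin{itemize}
\item[(a)] $F=2C+D_1+D_2$, where $D_i$ meets $C$ at one point $p_i$. The genera of $C$, $D_1$, $D_2$ are $2$, $h$, $0$, and $g=4+h$.
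\item[(b)] $F=9C+8D_1+7D_2$, where $C\cdot D_1=40$ and $C\cdot D_2=7$. The genera of $C$, $D_1$, $D_2$ are $h_0$, $h_1$, $h_2$, and $g=373+9h_0+8h_1+7h_2$.
\end{itemize}

\begin{figure}[h]
\begin{tikzpicture}[scale=0.85]
\begin{scope}
\draw (0,0)--(4,0);
\node[bullet] at (0,0){};
\node[bullet] at (2,0){};
\node[bullet] at (4,0){};
\node[above] at (0,0.1){$D_1$};
\node[above] at (2,0.1){$2C$};
\node[above] at (4,0.1){$D_2$};
\node[below] at (0,-0.1){$-2$};
\node[below] at (2,-0.1){$-1$};
\node[below] at (4,-0.1){$-2$};
\node at (2,-1.2){(a)};
\end{scope}
\begin{scope}[shift={(6.5,0)}]
\draw[double] (0,0)--(6,0);
\node[bullet] at (0,0){};
\node[bullet] at (3,0){};
\node[bullet] at (6,0){};
\node[above] at (0,0.1){$8D_1$};
\node[above] at (3,0.1){$9C$};
\node[above] at (6,0.1){$7D_2$};
\node[above] at (1.5,0){\footnotesize $40$ edges};
\node[above] at (4.5,0){\footnotesize $7$ edges};
\node[below] at (0,-0.1){$-45$};
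\node[below] at (3,-0.1){$-41$};
\node[below] at (6,-0.1){$-9$};
\node at (3,-1.2){(b)};
\end{scope}
\end{tikzpicture}
\caption{Dual graphs and self-intersections. The vertex $C$ is bad.}
\label{graphs}
\end{figure}

We call a deformation \emph{equisingular} if there is a holomorphic function $c(s)$ such that, near each point of $F$, the function $f-c(s)$ is a monomial in $x$ and $y$ for suitable coordinates $(x,y,s)$. Then each nearby surface has just one singular fiber, and it has the same dual graph, genera and multiplicities as $F$.

\begin{thm}\label{main}
\leavevmode
\begin{enumerate}
\item Let $f$ be a degeneration with singular fiber in family \textup{(a)}, and suppose that $p_1+p_2$ is not a canonical divisor of $C$. Then every deformation of $f$ is equisingular, so $f$ is atomic. For every $g\geq4$ there is such a degeneration that is topologically equivalent to one which splits into six fibers with one node each.
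\item Let $f$ be any degeneration with singular fiber in family \textup{(b)}. Then every deformation of $f$ is equisingular, so $f$ is absolutely atomic. Such degenerations exist for $g=373$ and for every $g\geq394$.
\end{enumerate}
\end{thm}

Part (1) disproves the Morsification conjecture in every genus $g\ge4$, and shows that being atomic is not a topological property. Part (2) disproves Takamura's conjecture. It also shows that no finite sequence of deformations can split a fiber in family (b).

The plan of the proof is the following. Let $m$ be the multiplicity of the bad vertex $C$. The part of the monodromy lying over $C$ is a periodic map $\varphi$, and the canceling pair $\varphi\cdot\varphi^{-1}$ is realized by a pencil $v^m=t\sigma$ on a ruled surface over $C$, with singular members at $t=0$ and $t=\infty$. We show that a deformation which is not equisingular gives a substitution in this pair. By this we mean a different pencil $v^m+b_2v^{m-2}+\cdots+b_m=t\sigma$ with the same member at $t=\infty$ and a prescribed shape over the nodes of $F$. We then exclude such pencils by counting zeros. Canceling pairs and substitutions also appear in~\cite{Ch}; our arguments use power series and need no computation in a mapping class group. The shape that appears over the nodes is the local model of Takamura's barking deformations~\cite{Ta2}, and our choice of coordinates follows the method of Hironaka's characteristic polyhedra~\cite{Hi}.

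\begin{remark}
The atomic degenerations constructed for part (1) have monodromy equal to a product of six right-handed Dehn twists, but none of their deformations realizes this relation. We do not know whether the fibers in family (b) split topologically. We also do not determine the least genus in which Takamura's conjecture fails; it lies between $6$ and $373$.
\end{remark}

\section{Substitutions at a bad vertex}

Throughout this section $F=mC+\sum_i\mu_iD_i$ has at least two components. All of them are smooth, the $D_i$ are pairwise disjoint and meet $C$ transversally, and
\begin{equation}\label{hyp}
m/2\leq\mu_i<m,\qquad \gcd(m,\mu_i)=1 .
\end{equation}
Thus either $m=2$ and all $\mu_i=1$, or $m\geq3$ and all $\mu_i\geq2$. Both families satisfy \eqref{hyp}. We fix a deformation $(f,s)\colon\cM\to\Delta\times\Delta'$.

We first extract the leading term of the deformation along a component $X$ of multiplicity $n\geq2$. Let $X^\circ$ be the connected curve obtained by removing the nodes of $F$ from $X$. A \emph{chart along $X$} is a system of coordinates $(z,y,s)$ on $\cM$, at a point of $X^\circ$, in which $X=\{y=s=0\}$. For a real number $\rho>0$ and a holomorphic function $H=\sum H_{jk}(z)y^js^k$, put
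\[
\nu_\rho(H)=\min\{\,j\rho+k \mid H_{jk}\not\equiv0\,\}.
\]
The chart is \emph{$\rho$-adapted} if $\nu_\rho(f-c)\geq n\rho$ for some $c\in\C\{s\}$. In that case, the \emph{initial form} is obtained by keeping the terms of $f-c$ with $j\rho+k=n\rho$ and setting $s=1$. It is a polynomial of degree $n$ in $y$, and its leading term is the term of degree $n$ of $f|_M$.

The chart is \emph{centered} if $\partial_y^{n-1}f$ vanishes on $\{y=0\}$. On $M$ this derivative is a unit times $y$. So any chart becomes centered after replacing $y$ by $y-\eta(z,s)$, for a unique $\eta$ with $\eta(z,0)=0$. Similarly, to \emph{center} a polynomial of degree $n$ is to translate the variable so that the term of degree $n-1$ disappears. Below, the coefficient of $s^\rho$ in a series is understood to be zero when $\rho\notin\Z$.

\begin{lem}\label{charts}
Let $(z,y,s)$ be a $\rho$-adapted chart, and let $(z',y',s)$ be another chart at the same point. The second chart is $\rho$-adapted if and only if $\nu_\rho(y')\geq\rho$, and this holds whenever it is centered. In that case the two charts define the same $\nu_\rho$. Their initial forms, taken with the same $c$, are related by $y'=u_0(z)y+\bar\eta(z)$, where $u_0$ is the transition function of the normal bundle of $X$ in $M$ and $\bar\eta$ is the coefficient of $s^\rho$ in $y'|_{y=0}$.
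\end{lem}

\begin{proof}
Write $y'=uy+\eta(z,s)$ with $u$ a unit. The inequality $\nu_\rho(y')\geq\rho$ says that $s^{\lceil\rho\rceil}$ divides $\eta$. Suppose that it holds. Then $y=u^{-1}(y'-\eta)$ has weight at least $\rho$ in the second chart. The ideal $\{\nu_\rho\geq w\}$ is generated by the monomials $y^js^k$ with $j\rho+k\geq w$, so the two charts give the same ideals. Hence the second chart is $\rho$-adapted, and taking terms of lowest weight gives the relation between the initial forms.

Now let the second chart be arbitrary, and let $(z',y'',s)$ be the centered chart obtained from it. The vector field $\partial_{y'}$ is a holomorphic combination of $\partial_z$ and $\partial_y$, so it lowers $\nu_\rho$ by at most $\rho$. Therefore
\begin{equation}\label{derivative}
\nu_\rho(\partial_{y'}^{\,n-1}f)\geq\rho .
\end{equation}
Since $\partial_{y'}^{\,n-1}f$ is a unit times $y''$, we get $\nu_\rho(y'')\geq\rho$. This proves the claim about centered charts. If the second chart is $\rho$-adapted, the same argument shows that it defines the same $\nu_\rho$ as $(z',y'',s)$, and so $\nu_\rho(y')\geq\rho$.
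\end{proof}

Write $f=\sum_jf_j(z,s)y^j$ in a chart. The chart is $\rho$-adapted exactly when $\rho$ is at most
\begin{equation}\label{theta}
\min\left\{\frac{\ord_s\partial_zf_0}{n},\ \frac{\ord_sf_j}{n-j}\ \ (1\leq j\leq n-1)\right\}\ \in\ \tfrac1{n!}\Z_{>0}\cup\{\infty\}.
\end{equation}
By Lemma~\ref{charts} and the connectedness of $X^\circ$, all centered charts give the same number \eqref{theta}. We denote it by $\theta_X$. For finite $\rho\leq\theta_X$, all $\rho$-adapted charts define the same valuation $\nu^X_\rho$, and the series $c$ is unique up to terms of order at least $n\rho$. There are two cases.
\begin{itemize}
\item If $\theta_X=\infty$, there is a single $c_X\in\C\{s\}$ such that $f-c_X$ is a unit times $y^n$ in every centered chart.
\item If $\theta_X<\infty$, a single polynomial $c_X(s)$ serves as $c$ for $\rho=\theta_X$ at all points of $X^\circ$. The initial forms in centered charts have no term of degree $n-1$, so $\bar\eta=0$ for a change between two such charts. Hence they glue to a fiberwise polynomial function $P_X$ on the normal bundle $N_X$ over $X^\circ$. By \eqref{theta}, $P_X$ is not the sum of its leading term and a constant.
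\end{itemize}
In both cases $c_X$ serves as $c$ for every finite $\rho\leq\theta_X$.

Next we turn to the nodes. At a node on $X$, choose coordinates $(z,y)$ on $M$ with $X=\{y=0\}$ and $f=z^{n'}y^n$. Consider a polynomial in $y$ with leading term $z^{n'}y^n$, whose coefficients are Laurent series in $z$. We call it \emph{tame} if each of its monomials $z^iy^j$ satisfies $ni\geq n'j$. If $z$ and $y$ are given the weights $n$ and $-n'$, this says that all weights are nonnegative. Centering a tame polynomial translates $y$ by terms of weight at least $-n'$, so the result is again tame.

\begin{lem}\label{tame}
If $\theta_X<\infty$, there is a node at which $P_X$ is not tame.
\end{lem}

\begin{proof}
Suppose that $P_X$ is tame at every node $p\in X$, and let $n_p$ be the multiplicity of the other branch at $p$. The coefficient of $y^j$ is then a holomorphic section of $N_X^{-j}$ on $X$, vanishing to order at least $\lceil jn_p/n\rceil$ at each $p$. Since $F\cdot X=0$, this bundle has degree $\sum_pjn_p/n$. For $0<j<n$ the numbers $jn_p/n$ are not integers, by \eqref{hyp}, so the section is zero. For $j=0$ it is a constant. Thus $P_X$ is the sum of its leading term and a constant, which is a contradiction.
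\end{proof}

The next lemma compares the two sides of a node.

\begin{lem}\label{node}
Let $D$ be one of the $D_i$, with multiplicity $\mu$, and let $p\in C\cap D$. Let $\lambda>0$ be a real number with $\lambda\leq m\theta_C$. If $\mu\geq2$, assume also that $\lambda\leq\mu\theta_D$.
\begin{enumerate}
\item If $\mu\geq2$, then $\ord_s(c_C-c_D)\geq\lambda$.
\item If $\mu\geq2$ and $\lambda=\mu\theta_D$, then $P_D$ is tame at $p$.
\item Suppose that $\lambda=m\theta_C$, and let $(x,y)$ be coordinates on $M$ at $p$ with $f=x^\mu y^m$. Then $P_C$ is obtained by centering a polynomial $P(x,y)$ such that $x^{m-\mu}P(x,v/x)$ is holomorphic at $x=0$ and
\[
x^{m-\mu}P(x,v/x)\big|_{x=0}=v^{m-\mu}(v+e)^\mu
\]
for some $e\in\C$. If $e=0$, then $P_C$ is tame at $p$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\theta=\lambda/m$ and $\kappa=\lambda/\mu$, so that $\theta<\kappa\leq2\theta$ by \eqref{hyp}. Extend $x$ and $y$ to coordinates $(x,y,s)$ on $\cM$. We will only change $x$ and $y$ by multiples of $s$. Note that $C=\{y=s=0\}$ and $D=\{x=s=0\}$.

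\emph{Step 1. We may assume that $(x,y,s)$ is $\theta$-adapted along $C$.} Let $\beta$ be the number \eqref{theta} for this chart, taken at points with $x\neq0$, and suppose that $\beta<\theta$. The centered chart $(x,y-\eta,s)$ is $\theta$-adapted, so its initial form for $\rho=\beta$ and $c=c_C$ consists of the leading term alone. By Lemma~\ref{charts}, the initial form in our chart is $x^\mu(y-\bar\eta(x))^m$, where $\bar\eta$ is the coefficient of $s^\beta$ in $\eta$. The function $\bar\eta$ is holomorphic on a punctured disk. It is not zero by the definition of $\beta$, so $\beta$ is an integer. Since $f$ is holomorphic at $p$, the coefficient $x^\mu\bar\eta^{\,m}$ is bounded. As $\mu<m$, it follows that $\bar\eta$ is holomorphic at $x=0$. Replacing $y$ by $y-\bar\eta(x)s^\beta$ therefore gives coordinates at $p$ with a larger $\beta$. By \eqref{theta} we reach $\beta\geq\theta$ after finitely many steps.

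Suppose that $m=2$ and $\mu=1$. Only (3) has to be proved. The initial form is $P=xy^2+a_1(x)y+a_0(x)$ with $a_0$ and $a_1$ holomorphic, so $xP(x,v/x)=v^2+a_1v+xa_0$. This gives (3) with $e=a_1(0)$. From now on $\mu\geq2$.

\emph{Step 2. After changing $x$, there is $\epsilon\in\C\{s\}$ with $\ord_s\epsilon\geq\theta$ such that the chart $(y,\xi,s)$, where $\xi=x+\epsilon/y$, is $\kappa$-adapted along $D$.} By Step 1, the coefficient of $s^k$ in $f-c_C$ is divisible by $y^m$ if $k<\theta$, and by $y^{m-1}$ if $k<2\theta$. Since $\kappa\leq2\theta$, we get
\[
G:=\frac{\partial_x^{\,\mu-1}f}{\mu!\,y^m}\equiv x_1+\frac{\gamma}{y}\pmod{s^{\lceil\kappa\rceil}},
\]
where $x_1$ and $\gamma$ are holomorphic at $p$, $x_1\equiv x \pmod s$, and $s^{\lceil\theta\rceil}$ divides $\gamma$. Write $\gamma=\epsilon(s)+x_1\gamma_1+y\gamma_2$, with $\epsilon$, $\gamma_1$, $\gamma_2$ holomorphic and divisible by $s^{\lceil\theta\rceil}$. Since $2\lceil\theta\rceil\geq\lceil\kappa\rceil$,
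\[
G\equiv\Bigl(1+\frac{\gamma_1}{y}\Bigr)\Bigl(x_1+\gamma_2+\frac{\epsilon}{y}\Bigr)\pmod{s^{\lceil\kappa\rceil}}.
\]
We take $x_1+\gamma_2$ as the new $x$. This does not affect Step 1, by Lemma~\ref{charts}. Along $D^\circ$ the functions $y$ and $1+\gamma_1/y$ are units, and $\nu^D_\kappa(G)\geq\kappa$ by \eqref{derivative}. Hence $\nu_\kappa^D(\xi)\geq\kappa$, and the claim follows from Lemma~\ref{charts}.

\emph{Step 3. Comparison.} Substitute $x=\xi-\epsilon/y$ in the Taylor series of $f-c_C$:
\[
f-c_C=\sum_{i\geq0,\ j\in\Z,\ k\geq0}d_{ijk}\,\xi^iy^js^k .
\]
Each $d_{ijk}$ is a finite sum because $\epsilon(0)=0$, and this is the expansion of $f-c_C$ in the chart $(y,\xi,s)$. If $x,\xi,y,s$ have weights $0,0,\theta,1$, all terms of $\epsilon/y$ have nonnegative weight. So Step 1 gives
\begin{equation}\label{Cside}
j\theta+k\geq\lambda\quad\text{whenever } d_{ijk}\neq0 .
\end{equation}
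By Step 2, all terms of $f-c_D$ satisfy $i\kappa+k\geq\lambda$. Looking at the terms with $i=j=0$ in both statements proves (1). It follows that
\begin{equation}\label{Dside}
i\kappa+k\geq\lambda\quad\text{whenever } d_{ijk}\neq0 .
\end{equation}

Suppose that $\lambda=\mu\theta_D$. Up to a constant, the initial form along $D$ consists of the terms with $i\kappa+k=\lambda$. By \eqref{Cside} they satisfy $j\theta\geq i\kappa$, that is, $\mu j\geq mi$. So this form is tame, and so is its centering $P_D$. This proves (2).

Suppose that $\lambda=m\theta_C$. Let $P(x,y)$ be the initial form along $C$ in the chart $(x,y,s)$, and let $e$ be the coefficient of $s^\theta$ in $\epsilon$. Then
\[
P(\xi-e/y,\,y)=\sum_{j\theta+k=\lambda}d_{ijk}\,\xi^iy^j .
\]
The terms on the right satisfy $j\leq m$, and $mi\geq\mu j$ by \eqref{Dside}. If $e=0$, this says that $P$ is tame. For any $e$, give $x$ and $\xi$ degree $1$ and give $y$ degree $-1$, so that the substitution $\xi=x+e/y$ is homogeneous. The inequalities $j\leq m$ and $mi\geq\mu j$ imply
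\[
i-j\ \geq\ -\frac{m-\mu}{m}\,j\ \geq\ \mu-m,
\]
with equality only for $(i,j)=(\mu,m)$. Hence the part of $P$ of lowest degree is $\xi^\mu y^m=y^{m-\mu}(xy+e)^\mu$, of degree $\mu-m$. Putting $y=v/x$ proves (3).
\end{proof}

We now describe the canceling pair. For a node $p$, let $\mu_p$ be the multiplicity of the branch other than $C$. Put $L=N_C\otimes\cO_C(\sum_pp)$, where the sum is over all nodes. Since $F$ is the divisor of a function,
\begin{equation}\label{L}
L^m\cong\cO_C\Bigl(\sum_p(m-\mu_p)\,p\Bigr).
\end{equation}
The degree of $L$ is the valence of $C$ minus $|C^2|$, so it measures how bad the vertex $C$ is. Over $C^\circ$ we have $L=N_C$, and at a node $v=xy$ is a fiber coordinate on $L$. The leading term of $f$ along $C$ is $v^m/\sigma$, where $\sigma$ is a section of $L^m$ with the divisor in \eqref{L}. Its level sets form the pencil $v^m=t\sigma$ of the introduction, and the polynomial $R$ below defines the substituted pencil $R(v)=t\sigma$.

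\begin{prop}\label{substitution}
Suppose that $F$ satisfies \eqref{hyp} and that $f$ has a deformation which is not equisingular. Then there is a polynomial
\[
R(v)=v^m+b_2v^{m-2}+\cdots+b_m,\qquad b_k\in H^0(C,L^k),
\]
whose value at each node $p$ has the form
\begin{equation}\label{shape}
R(v)|_p=(v-\mu_pu_p)^{m-\mu_p}\bigl(v+(m-\mu_p)u_p\bigr)^{\mu_p},\qquad u_p\in L|_p,
\end{equation}
with $u_p\neq0$ for at least one node.
\end{prop}

\begin{proof}
Let $\lambda$ be the least of the numbers $m\theta_C$ and $\mu_i\theta_{D_i}$, where the latter are omitted if $m=2$.

Suppose that $\lambda=\infty$. If $m\geq3$, then Lemma~\ref{node}(1) applies to all positive real numbers, so $c_{D_i}=c_C$ for all $i$. Thus at each smooth point of $F_{\mathrm{red}}$, the function $f-c_C$ is a unit times a power of a coordinate, and the exponent is the multiplicity of $F$. This is also true for $m=2$, since $f-c_C$ is itself a coordinate along $D_i^\circ$. At a node, where $f|_M=x^\mu y^m$, decompose $f-c_C$ into irreducible factors in the local ring of $\cM$. Each factor restricts on $M$ to a unit times a nonconstant monomial. By the description at nearby points, exactly one factor vanishes on $C$; its exponent is $m$, and its restriction to $M$ vanishes to order one along $C$. The same holds for the other branch, with exponent $\mu$. The two factors are different because $\mu\neq m$, so together with $s$ they form a system of coordinates. After absorbing units into the coordinates, we see that the deformation is equisingular. Hence $\lambda<\infty$.

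If $\lambda=\mu_i\theta_{D_i}$ for some $i$, then $P_{D_i}$ is tame at all its nodes by Lemma~\ref{node}(2). This contradicts Lemma~\ref{tame}. Therefore $\lambda=m\theta_C$, and we put $R=\sigma P_C$. This is a monic centered polynomial, and its coefficients $b_k$ are holomorphic sections of $L^k$ over $C^\circ$. By Lemma~\ref{node}(3) they extend over each node $p$, and $R|_p$ is the centering of $v^{m-\mu_p}(v+e)^{\mu_p}$. This is \eqref{shape} with $u_p=e/m$. If every $u_p$ were zero, then $P_C$ would be tame at all nodes, again contradicting Lemma~\ref{tame}.
\end{proof}

We now prove Theorem~\ref{main} by treating the two families in turn.

\subsection{Fibers in family (a)}
Here $m=2$ and $L^2\cong\cO_C(p_1+p_2)$. If $p_1+p_2$ is not canonical, the Riemann--Roch theorem shows that $H^0(C,L^2)$ is spanned by $\sigma$. So every section $b_2$ vanishes at both nodes. Since $b_2(p)=-u_p^2$ in \eqref{shape}, Proposition~\ref{substitution} shows that all deformations are equisingular.

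It remains to construct the examples. Let $C$ be a curve of genus two with points $p_1\neq p_2$. Choose a square root $L$ of $\cO_C(p_1+p_2)$ and a section $\sigma$ of $L^2$ with divisor $p_1+p_2$. The surface
\[
\{v^2=t\sigma\}\subset L\times\Delta
\]
has two $A_1$ points, and the function $t$ on its minimal resolution is a degeneration of genus four. In the coordinates $x=\sigma$ and $y=v/x$ we have $t=xy^2$. So the singular fiber is $2C+D_1+D_2$, where $D_1$ and $D_2$ are the exceptional spheres.

Suppose that $p_1+p_2$ is canonical. Then a substitution does exist. It is the one underlying the Lefschetz fibrations of Matsumoto, Cadavid and Korkmaz~\cite{Ma,Ca,Ko}. Complete $\sigma$ to a basis $\sigma,\tau$ of $H^0(C,K_C)$. These sections have no common zero. The threefold
\[
\{v^2-s^2\tau=t\sigma\}\subset L\times\Delta\times\Delta'
\]
is smooth over $\Delta'$ except at two points, where it has the local equation $(v-s)(v+s)=tx$. A small resolution is a deformation of our degeneration. For $s\neq0$, the fiber over $t$ is the double cover of $C$ branched along the divisor of $s^2\tau+t\sigma$. It is singular exactly when this divisor is twice a Weierstrass point, and then it has one node. As $p_1\neq p_2$, this happens for six finite values of $t$, which tend to $0$ with $s$. So the fiber splits into six fibers with one node each.

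To reach genus $4+h$ we add genus to the fiber. The map $(t,s)$ is a submersion at a point of $D_1\setminus C$. After shrinking $\Delta$ and $\Delta'$, this point has a neighborhood $U\times\Delta\times\Delta'$, where $U$ is a disk. Replace it by $B\times\Delta\times\Delta'$, where $B$ is a Riemann surface of genus $h$ with one end, identified with an outer annulus of $U$. This raises the genus of $D_1$ to $h$ and does not change the critical points. The same operation applies to a single degeneration.

Finally, move $p_2$ slightly, so that $p_1+p_2$ is no longer canonical, and let $L$, $\sigma$ and $U$ vary with it. The new degeneration is atomic by the first paragraph. Its monodromy is conjugate to that of the degeneration which splits, so the two are topologically equivalent by the theorem of Matsumoto and Montesinos~\cite{MM}: relatively minimal degenerations of genus at least two with conjugate monodromies are topologically equivalent. This proves Theorem~\ref{main}(1).

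\subsection{Fibers in family (b)}
Here $m=9$ and $\deg L=47-41=6$. Suppose that some deformation is not equisingular, and let $R$ be given by Proposition~\ref{substitution}. At the $40$ nodes on $D_1$ and at the $7$ nodes on $D_2$, respectively, \eqref{shape} reads
\begin{align*}
(v-8u_p)(v+u_p)^8&=v^9-36u_p^2v^7-168u_p^3v^6+\cdots,\\
(v-7u_p)^2(v+2u_p)^7&=v^9-63u_p^2v^7-210u_p^3v^6+\cdots.
\end{align*}
Consider the section
\[
T=81\,b_3^2+49\,b_2^3\in H^0(C,L^6).
\]
Since $81\cdot168^2=49\cdot36^3$, it vanishes at the $40$ nodes on $D_1$. But $\deg L^6=36$, so $T=0$. Since $81\cdot210^2\neq49\cdot63^3$, it follows that $u_p=0$ at the $7$ nodes on $D_2$, and so $b_2$ vanishes there. If $b_2$ were not identically zero, the identity $T=0$ would force all its zeros to have even order. It would then have at least $14$ zeros counted with multiplicity, whereas $\deg L^2=12$. Hence $b_2=0$, and $u_p=0$ at every node. This contradicts Proposition~\ref{substitution}.

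The argument used only the multiplicities and the intersection numbers. A degeneration topologically equivalent to one in family (b) is again in family (b), so all these degenerations are absolutely atomic.

For existence we use a theorem of Winters~\cite{Wi}: a connected normal crossing configuration of smooth curves $X_i$, with prescribed genera and multiplicities $n_i$, occurs as a fiber of a smooth complex surface over a curve provided that $n_i$ divides $\sum_{j\neq i}n_j\,X_i\cdot X_j$ for all $i$. In our case
\[
8\cdot40+7\cdot7=9\cdot41,\qquad 9\cdot40=8\cdot45,\qquad 9\cdot7=7\cdot9,
\]
which also gives the self-intersections in Figure~\ref{graphs}. The nearby fibers are connected because the multiplicities have no common factor. By the adjunction formula,
\[
2g-2=9(2h_0+39)+8(2h_1+43)+7(2h_2+7),
\]
that is, $g=373+9h_0+8h_1+7h_2$. Every integer that is at least $21$ is a nonnegative integer combination of $7$, $8$ and $9$, so every $g\geq394$ occurs. This proves Theorem~\ref{main}(2).

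\end{document}
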